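# The spectral gap of the open ASEP: a time-reversal perspective

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Gier and Essler used the Bethe ansatz to predict the limiting spectral gap of the open asymmetric simple exclusion process in its low and high density phases. Their formula has a "dynamical transition" that is absent from the stationary phase diagram. We determine the limit rigorously throughout these phases, for every asymmetry, and show that it is a lower bound for the gap at every system size. The result confirms the prediction, including the transition, for the totally asymmetric process and whenever the asymmetry exceeds an explicit threshold. Below that threshold two other formulas take over. The proof does not use the Bethe ansatz. It rests on a change of measure at the boundary combined with time reversal, an idea we take from the work of Dunlap, Gu and Rosati on the open KPZ equation.

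## 1 Introduction

Fix $q\in[0,1)$, $\alpha,\beta>0$ and $\gamma,\delta\ge0$. The *open asymmetric simple exclusion process* (ASEP) on $N\ge2$ sites is the Markov chain $(\eta_t)$ on $\{0,1\}^N$ with transition rates

$$
\text{bulk: } 10\xrightarrow{1}01,\ \ 01\xrightarrow{q}10;\qquad
\text{site }1:\ 0\xrightarrow{\alpha}1,\ \ 1\xrightarrow{\gamma}0;\qquad
\text{site }N:\ 1\xrightarrow{\beta}0,\ \ 0\xrightarrow{\delta}1 .
$$

It is irreducible and, in general, not reversible. We write $\mathcal L$ for its generator and $\pi_N$ for its invariant measure. Our goal is to compute the *spectral gap*

$$
\lambda_N:=\min\{-\operatorname{Re}\mu:\ \mu\neq0\text{ is an eigenvalue of }\mathcal L\}
$$

as $N\to\infty$.

The phase diagram is described by the largest roots $a,b\ge0$ of

$$
(\alpha a-\gamma)(1+a)=(1-q)a,\qquad(\beta b-\delta)(1+b)=(1-q)b. \tag{1.1}
$$

The two reservoirs have effective densities $\rho_{\mathrm L}=1/(1+a)$ and $\rho_{\mathrm R}=b/(1+b)$. The *low density phase* is $a>\max\{1,b\}$. The *high density phase* is its image under reflection and particle–hole exchange, which swap $a$ and $b$. It therefore suffices to treat the former.

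Domain wall theory [7, 13] models the slowest mode as a shock performing a biased random walk, and suggests that

$$
\lim_{N\to\infty}\lambda_N=(1-q)\Big(\frac1{1+a}+\frac1{1+b}-\frac2{1+\sqrt{ab}}\Big). \tag{1.2}
$$

De Gier and Essler [4] analyzed the Bethe equations for $q=0$, and later for $q>0$ [5]. For $q=0$ they found that (1.2) holds only if $b\ge a^{-1/3}$, and that for smaller $b$ the gap stays at its value at $b=a^{-1/3}$. This *dynamical transition* was confirmed numerically in [20]. The derivation assumes a description of the Bethe roots of the first excited state. We know of no proof, even for $q=0$.

Our argument has three ingredients:

1. a change of measure at the reservoirs, which after time reversal produces an ordinary exclusion process and an explicit boundary flux;
2. inequalities that compare the survival of a second class particle with currents;
3. laws of large numbers for the reversed process, which describe the boundary layers under the changed measure.

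Here is the main result. We use the convention $1/0=\infty$.

**Theorem 1.1.** *Suppose that $a>\max\{1,b\}$. Define*

$$
z:=\min\Big\{\sqrt{a/b},\ a^{2/3},\ 1/q\Big\},\qquad c:=\max\{b,z^{-1/2}\},\qquad \rho:=\frac z{z+a},\qquad\sigma:=\frac1{1+zc},
$$

*and*

$$
\lambda:=(1-q)\Big(\frac1{1+a}+\frac1{1+c}-\rho-\sigma\Big). \tag{1.3}
$$

*Then $\lambda_N\ge\lambda$ for every $N\ge2$, and $\lim_{N\to\infty}\lambda_N=\lambda$. Moreover, there is a constant $C$, depending only on the rates, such that*

$$
\|\operatorname{Law}(\eta_t)-\pi_N\|_{\mathrm{TV}}\le e^{CN-\lambda t}
$$

*for all $N$, all $t\ge0$ and all initial conditions.*

The formula has four regimes.

| Regime | Conditions | $\lambda/(1-q)$ |
|---|---|---|
| I | $b\ge a^{-1/3}$, $b\ge q^2a$ | $\frac1{1+a}+\frac1{1+b}-\frac2{1+\sqrt{ab}}$ |
| II | $b\le a^{-1/3}$, $a\le q^{-3/2}$ | $\frac1{1+a}+\frac1{1+a^{-1/3}}-\frac2{1+a^{1/3}}$ |
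| III | $\sqrt q\le b\le q^2a$ | $\frac1{1+a}-\frac1{1+qa}+\frac1{1+b}-\frac q{q+b}$ |
| IV | $b\le\sqrt q$, $a\ge q^{-3/2}$ | $\frac1{1+a}-\frac1{1+qa}+\frac{1-\sqrt q}{1+\sqrt q}$ |

Regimes I and II are those of de Gier and Essler. Regimes III and IV exist only for $q>0$, and we have not seen them in the literature. Two special cases serve as checks. As $a\to\infty$, regime IV gives $(1-\sqrt q)^2$, the relaxation rate of a single biased walker. On the curve $ab=1/q$, where a shock performs an exact random walk [14], regime IV agrees with (1.2).

### 1.1 Our method

Dunlap, Gu and Rosati [8] identify the invariant measure of the open KPZ equation by treating the boundary conditions as a change of measure and rewriting it in reversed time. What remains is a time-integrated boundary flux with an explicit exponential moment. Proposition 2.2 is a lattice version of this mechanism. We apply it to *auxiliary* systems, which have one true reservoir and one reservoir that we are free to choose, or two chosen reservoirs.

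#### 1.1.1 A toy example

Take $q=0$ and $\alpha<\beta\ll1$. The currents $J_0$ and $J_N$ through the two ends are then nearly independent Poisson processes. The system remembers its initial state until it becomes empty or full. Avoiding this forces $|J_0-J_N|\le N$, which for any $z\geq 1$ has probability at most

$$
z^N\,\mathbb E[z^{J_0(t)}]\,\mathbb E[z^{-J_N(t)}]\approx z^N\exp\{(\alpha(z-1)+\beta(z^{-1}-1))t\}.
$$

The best choice, $z=\sqrt{\beta/\alpha}$, gives the rate $(\sqrt\beta-\sqrt\alpha)^2$. This rate is sharp, because the two currents balance under the measure tilted by $z^{J_0-J_N}$.

In general the currents are neither Poisson nor independent. For $q>0$, memory can also persist when they do not balance.

#### 1.1.2 Key steps in the proof

The gap is the decay rate of the survival probability of one second class particle. We bound this probability by an exponential moment of the difference of the currents in two auxiliary systems. The Harris inequality separates the two currents, and time reversal evaluates each factor. This gives $\lambda_N\ge\lambda$.

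For the converse we tilt by the same two exponentials. Time reversal shows that the first tilt raises the density near the left reservoir to $\rho$. The second creates a bottleneck with a jam of density $1-\sigma$ behind it. If $\rho=\sigma$, the two regions meet in a standing shock, which traps the second class particle. If $\rho<\sigma$, we make up the missing current by inserting particles, at the price of a factor $q$ each.

The bottleneck sits at the right reservoir when $c=b$, and in the bulk when $c>b$. The dynamical transition is thus the point at which the cheapest bottleneck detaches from the boundary.

### 1.2 Related work

In the low and high density phases the mixing time is of order $N$ [12], with cutoff for $q=0$ [9]. These results do not identify the gap. The closed system is reversible, and its gap and mixing time are known [2, 15].

Several of our tools have antecedents. The case $F\equiv1$ of Proposition 2.2 is an open-boundary relative of the generating function of Rains [21] and Emrah, Janjigian and Seppäläinen [10]. The eigenvalue it gives appears in the physics literature on current fluctuations [6, 17]. Pricing an antishock or a boundary layer through its time reversal goes back to Jensen and Varadhan [23] and to Bodineau and Derrida [3]. Geometric weights on ordered discrepancies come from [1, 11]. Lemma 4.1 is a generator form of the order-preserving coupling of Balázs and Seppäläinen [1].

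We do not treat the finite-size corrections to $\lambda_N$. Nor do we treat the maximal current phase and the coexistence line, where the gap is predicted to vanish.

### 1.3 Outline of the paper

Section 2 introduces the couplings and the time reversal. In Section 3 we prove Theorem 1.1, assuming Propositions 3.1 and 3.2 and Lemma 3.3. The two propositions are proved in Sections 4 and 5. The lemma, and the laws of large numbers that we need, are proved in Appendix A.

### 1.4 Notation

We write $e_x$ for the configuration with a single particle at $x$, and $f(u):=(1-q)u(1-u)$. We use the convention $0^0=1$. The definitions in Theorem 1.1 give

$$
z>1,\qquad z/a\le z^{-1/2}\le c,\qquad z^2c\le a,\qquad \rho_{\mathrm L}<\rho\le\sigma<\tfrac12 . \tag{1.4}
$$

If $z$ equals $\sqrt{a/b}$ or $a^{2/3}$, then $z^2c=a$, that is, $\rho=\sigma$. Hence

$$
\rho<\sigma\quad\Longrightarrow\quad q>0\text{ and }z=1/q. \tag{1.5}
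$$

## 2 Couplings, time reversal, and second class particles

### 2.1 Clocks and heights

Bond $x\in\{0,\dots,N\}$ lies between sites $x$ and $x+1$, where sites $0$ and $N+1$ stand for the reservoirs. The bonds carry independent *forward* Poisson clocks of rates $\alpha,1,\dots,1,\beta$ and *backward* clocks of rates $\gamma,q,\dots,q,\delta$. A forward ring moves a particle across the bond to the right if possible, and a backward ring moves one to the left.

Let $J_x(t)$ be the net current through bond $x$ up to time $t$. A superscript indicates the process when needed. Set $h_t(x):=J_x(t)-\sum_{y\le x}\eta_0(y)$, so that $h_t(x-1)-h_t(x)=\eta_t(x)$. A forward or backward ring at $x$ replaces $h(x)$ by

$$
\min\{h(x-1),\,h(x+1)+1\}\qquad\text{or}\qquad\max\{h(x-1)-1,\,h(x+1)\},
$$

respectively, where entries outside $\{0,\dots,N\}$ are omitted. These maps are monotone and commute with adding constants. We use the following standard facts.

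* **(M1)** Currents are nondecreasing in the set of forward rings and nonincreasing in the set of backward rings. Under common clocks, the supremum distance between two height functions does not increase.
* **(M2)** Common clocks preserve the sitewise order $\eta\le\zeta$. They never create a *discrepancy*, meaning a site where $\eta$ and $\zeta$ differ. The order is also preserved if $\zeta$ has extra forward rings at bond $0$, or if $\eta$ has extra forward rings at bond $N$.

**Lemma 2.1.** *Consider exclusion processes driven by clocks of total rate at most $R$ at each bond. Let $T=\varepsilon N$ and $\ell=\lfloor N/100\rfloor$. If $\varepsilon$ is small enough in terms of $R$, then for large $N$ there is an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\le e^{-N}$ on which the following holds. Whenever two processes use the same clocks and update rules within distance $\ell$ of $x$,*

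$$
|J_x(T)-J'_x(T)|\le\max_{|y-x|\le\ell}\big|(h_0(y)-h_0(x))-(h_0'(y)-h'_0(x))\big| .
$$

*Proof.* Let $\mathcal G$ be the event that no $\ell$ consecutive bonds ring in order of position, in either direction, during $[0,T]$. Then $\mathbb P(\mathcal G^c)\le2(N+1)(RT)^\ell/\ell!$, which is at most $e^{-N}$ for small $\varepsilon$. On $\mathcal G$, the height $h_T(x)$ is determined by the clocks and the initial heights within distance $\ell$ of $x$. As a function of those heights, it is monotone and commutes with adding constants. ∎

For $s>0$, put

$$
\alpha(s):=\frac\gamma s+\frac{1-q}{1+s},\qquad\beta(s):=\frac\delta s+\frac{1-q}{1+s}.
$$

We write $\mathrm{ASEP}(s,s')$ for the process with rates $\alpha(s),\beta(s'),\gamma,\delta$. Its parameters in the sense of (1.1) are $s$ and $s'$. Both functions are decreasing. Also $\alpha(a)=\alpha$, and $\beta(s')\le\beta$ whenever $s'\ge b$.

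### 2.2 Time reversal

Suppose in this subsection that $a,b>0$. Let $\hat\eta$ be the exclusion process whose particles jump *left* at rate $1$ and *right* at rate $q$, with boundary rates

$$
\text{site }1:\ 1\xrightarrow{\alpha a}0,\ \ 0\xrightarrow{\gamma/a}1;\qquad\text{site }N:\ 0\xrightarrow{\beta b}1,\ \ 1\xrightarrow{\delta/b}0 .
$$

By (1.1), the mirror image of $\hat\eta$ is an open ASEP with parameters $(1/b,1/a)$, and $1-\hat\eta$ is an open ASEP with parameters $(1/a,1/b)$. So $\hat\eta$ has the same reservoir densities as $\eta$ and the opposite drift.

Let $\nu^x$ be the product measure with density $\rho_{\mathrm L}$ on the sites $y\le x$ and density $\rho_{\mathrm R}$ on the sites $y>x$.

**Proposition 2.2.** *For every $x\in\{0,\dots,N\}$, every $T>0$ and every nonnegative path functional $F$,*

$$
\mathbb E_{\nu^x}\Big[(ab)^{J_x(T)}F\big((\eta_t)_{t\le T}\big)\Big]=e^{(1-q)(\rho_{\mathrm R}-\rho_{\mathrm L})T}\ \mathbb E_{\nu^x}\Big[F\big((\hat\eta_{T-t})_{t\le T}\big)\Big]. \tag{2.1}
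$$

*Proof.* The density of a path is the product of its initial weight, the rates of its jumps, and $\exp\{-\int_0^Tr(\eta_t)\,dt\}$, where $r$ is the total jump rate. By conservation of particles,

$$
\nu^x(\eta_0)\,(ab)^{J_x(T)}=\nu^x(\eta_T)\,a^{J_0(T)}b^{J_N(T)} .
$$

The factor $a^{J_0}b^{J_N}$ converts the rate of each jump of $\eta$ into the rate of the opposite jump of $\hat\eta$.

It remains to compare $r$ with the total jump rate $\hat r$ of $\hat\eta$. The bulk bonds contribute $(1-q)(\eta(N)-\eta(1))$ to $\hat r-r$, since the patterns $10$ and $01$ alternate. By (1.1), bond $0$ contributes

$$
\eta(1)(\alpha a-\gamma)+(1-\eta(1))(\gamma/a-\alpha)=(1-q)(\eta(1)-\rho_{\mathrm L}).
$$

Likewise bond $N$ contributes $(1-q)(\rho_{\mathrm R}-\eta(N))$. The sum is the constant $(1-q)(\rho_{\mathrm R}-\rho_{\mathrm L})$. ∎

In particular, the Bernoulli measure is stationary when $\rho_{\mathrm L}=\rho_{\mathrm R}$.

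### 2.3 The second class particle

Suppose that $\eta(x)=0$, and run $\eta$ and $\eta+e_x$ with common clocks. Their discrepancy $X_t$ is a *second class particle of $\eta$*. It is killed when a boundary clock rings while it occupies the adjacent site. Let $\mathcal K$ be the generator of the killed chain $(\eta_t,X_t)$. Let $S_t:=e^{t\mathcal K}1$ be the survival probability.

**Lemma 2.3.** *There is a nonzero function $g\ge0$ with $\mathcal Kg=-\lambda_Ng$.*

*Proof.* By the Perron–Frobenius theorem, $\mathcal K$ has a real eigenvalue $-\lambda'$ of maximal real part, with an eigenfunction $g\ge0$. Put $\nabla F(\eta,x):=F(\eta+e_x)-F(\eta)$, so that $\nabla\mathcal L=\mathcal K\nabla$. Every nonzero eigenvalue of $\mathcal L$ has a nonconstant eigenfunction, and is therefore an eigenvalue of $\mathcal K$. Thus $\lambda_N\ge\lambda'$.

Conversely, $S_t=\nabla e^{t\mathcal L}F$ for $F(\eta)=\sum_y\eta(y)$. Since $0$ is a simple eigenvalue of $\mathcal L$, this gives $S_t\le e^{-\lambda_Nt+o(t)}$. As $e^{-\lambda't}g\le\|g\|_\infty S_t$, we obtain $\lambda'\ge\lambda_N$. ∎

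## 3 Proof of the main theorem

We state the two main technical results and show how they combine. The first compares the gap with a difference of currents.

**Proposition 3.1.** *Let $s,s'>0$ satisfy $s\le a$ and $s'\ge b$. Let $\zeta$ be an $\mathrm{ASEP}(a,s')$. Let $\xi$ be the $\mathrm{ASEP}(s,s')$ obtained from it by adding a forward clock of rate $\alpha(s)-\alpha$ at bond $0$. There are a common deterministic initial condition and a constant $C_N$ such that*

$$
e^{-\lambda_Nt}\le C_N\,\mathbb E\Big[q^{J^\xi_N(t)-J^\zeta_N(t)}\Big]\qquad\text{for all }t\ge0 .
$$

The second bounds the survival probability from below at times of order $N$.

**Proposition 3.2.** *There is an $\varepsilon>0$ such that, for every fixed $n\in\mathbb N$,*

$$
\max_{\eta,x}S_{n\varepsilon N}(\eta,x)\ge\exp\{-\lambda n\varepsilon N-o(N)\}.
$$

The next lemma shows that such times are long enough to detect the gap.

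**Lemma 3.3.** *There is a constant $C$, independent of $N$, such that $S_t\le e^{CN-\lambda_Nt}$ for all $t\ge0$.*

*Proof of Theorem 1.1.* Apply Proposition 3.1 with $s=1/(zc)$ and $s'=c$. This is allowed, since $zc>1$ by (1.4). By (M1), $J_N^\xi\ge J_N^\zeta$. As $q\le1/z$, we may replace $q$ by $1/z$ in the expectation.

The Harris inequality for Poisson processes [16, Thm. 20.4] states that two square integrable functionals are nonnegatively correlated if both increase in the points of one region and decrease in the points of its complement. By (M1), it applies to $z^{J_N^\zeta}$ and $-z^{-J_N^\xi}$. Therefore

$$
e^{-\lambda_Nt}\le C_N\,\mathbb E\big[z^{J_N^\zeta(t)}\big]\,\mathbb E\big[z^{-J_N^\xi(t)}\big]. \tag{3.1}
$$

Since $z/a\le c$, property (M1) shows that $J_N^\zeta$ is at most the current of an $\mathrm{ASEP}(a,z/a)$. That process has parameter product $z$ and reservoir densities $\rho_{\mathrm L}$ and $\rho$. The process $\xi$ has parameter product $1/z$ and reservoir densities $1-\sigma$ and $c/(1+c)$. We apply (2.1) to both, with $x=N$ and $F\equiv1$. Since $\nu^N$ charges every configuration, (3.1) gives

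$$
e^{-\lambda_Nt}\le C_N'\exp\Big\{(1-q)\Big(\rho-\rho_{\mathrm L}+\sigma-\frac1{1+c}\Big)t\Big\}=C_N'e^{-\lambda t}.
$$

Letting $t\to\infty$ shows that $\lambda_N\ge\lambda$.

Proposition 3.2 and Lemma 3.3 give $\limsup_N\lambda_N\le\lambda+C/(n\varepsilon)$ for every $n$. Hence $\lambda_N\to\lambda$.

Finally, any two configurations are joined by at most $N$ single-site changes. The total variation distance to $\pi_N$ is therefore at most $N\max S_t$, and Lemma 3.3 gives the last claim. ∎

## 4 Analysis in the bulk: discrepancies and geometric weights

### 4.1 Proof of Proposition 3.1

Let $\eta$ be the original process. We obtain it from $\zeta$ by adding a forward clock of rate $\beta-\beta(s')$ at bond $N$. If $\eta,\zeta,\xi$ start from the same configuration, then $\eta\le\zeta\le\xi$ at all times by (M2).

With $g$ from Lemma 2.3, define

$$
G(\eta,y):=\max\{g(\eta,x):x\ge y,\ \eta(x)=0\},\qquad 1\le y\le N+1,
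$$

where $\max\varnothing=0$. This function is nonincreasing in $y$.

For a clock $\theta$ used by $\eta$, let $r_\theta$ be its rate and $\theta\eta$ the updated configuration. If $\zeta(y)=0$, let $\theta y$ be the updated position of a second class particle *of $\zeta$* at $y$. We set $\theta y=N+1$ if it is killed at bond $N$, and $\theta y=1$ if it is killed at bond $0$. If $\zeta$ does not use $\theta$, then $\theta y=y$.

**Lemma 4.1.** *If $\eta\le\zeta$ and $\zeta(y)=0$, then*

$$
\sum_\theta r_\theta\big(G(\theta\eta,\theta y)-G(\eta,y)\big)\ge-\lambda_NG(\eta,y). \tag{4.1}
$$

*Also $\mathcal LG(\cdot,1)\ge-\lambda_NG(\cdot,1)$.*

*Proof.* Choose $x\ge y$ with $g(\eta,x)=G(\eta,y)$. We show that each bond contributes at least as much to the left side of (4.1) as to $\mathcal Kg(\eta,x)$. For a single clock $\theta$, this is clear if the second class particle of $\eta$ at $x$ is killed or ends at a site $\ge\theta y$. This observation covers:

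* the boundary bonds, because $\theta y=y$ unless $x=y=N$, in which case $x$ is killed;
* the bulk bonds not touching $y$;
* the bonds joining $y$ to a site occupied in $\eta$, because then either $x=y$ and the two move together, or $x>y$ and $x$ does not move.

There remain the bonds joining $y$ to a site that is empty in $\eta$. Their clocks leave $\eta$ unchanged, so we drop it from the notation. The point $y$ crosses such a bond at some rate $r\in\{q,1\}$.

The bond $\{y-1,y\}$ contributes $r(G(y-1)-G(y))\ge0$. If $x>y$, its contribution to $\mathcal Kg$ is zero. If $x=y$, that contribution is $q(g(y-1)-g(y))\le q(G(y-1)-G(y))$.

The bond $\{y,y+1\}$ contributes $r(G(y+1)-G(y))\le0$. If $x=y$, this is at least $G(y+1)-G(y)\ge g(y+1)-g(y)$, which is the contribution to $\mathcal Kg$. If $x>y$, it is zero, while the contribution to $\mathcal Kg$ is either $0$ or $q(g(y)-g(x))\le0$.

This proves (4.1). The second claim is trivial if $\eta$ is full. Otherwise it follows clock by clock, taking $x$ to maximize $g(\eta,\cdot)$. ∎

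*Proof of Proposition 3.1.* Let $d(y):=J_y^\xi-J_y^\zeta\ge0$ and $w(y):=q^{d(y)}$. Let $D$ be the set of discrepancies between $\xi$ and $\zeta$. Then $d(y)=d(N)+|D\cap(y,N]|$, so that $w(y)-w(y-1)=(1-q)w(y)\mathbf 1_{y\in D}$. Define

$$
\Phi:=w(0)G(\eta,1)+(1-q)\sum_{y\in D}w(y)G(\eta,y).
$$

The weights sum to $w(N)$, so $\Phi\le\|g\|_\infty q^{d(N)}$. We compute the drift of $\Phi$.

* At a bulk bond containing at most one point of $D$, that point moves as a second class particle of $\zeta$ and keeps its weight.
* At a bulk bond $\{y,y+1\}\subseteq D$, nothing changes. The terms of (4.1) that belong to this bond also cancel, because $w(y)=qw(y+1)$:
$$
w(y)\big(G(\eta,y+1)-G(\eta,y)\big)+q\,w(y+1)\big(G(\eta,y)-G(\eta,y+1)\big)=0 .
$$
* At bond $N$, a clock used by $\zeta$ removes the term $y=N$, if present. All other weights are unchanged.
* At bond $0$, a discrepancy may be created or removed. This only transfers weight between the first term and the term $y=1$, and both multiply $G(\eta,1)$.

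The drift of $\Phi$ is therefore

$$
w(0)\,\mathcal LG(\cdot,1)(\eta)+(1-q)\sum_{y\in D}w(y)\sum_\theta r_\theta\big(G(\theta\eta,\theta y)-G(\eta,y)\big),
$$

which is at least $-\lambda_N\Phi$ by Lemma 4.1. Thus $\mathbb E\Phi_t\ge e^{-\lambda_Nt}G(\eta_0,1)$. We conclude by choosing $\eta_0$ with $G(\eta_0,1)>0$. ∎

### 4.2 Inserting a particle

For the opposite bound we need the cost of adding a particle to the left of the second class particle.

**Lemma 4.2.** *If $y<x$ and $\eta(y)=\eta(x)=0$, then $S_T(\eta,x)\ge q\,S_T(\eta+e_y,x)$ for all $T\ge0$.*

*Proof.* Run $\eta$, $\eta+e_y$ and $\eta+e_y+e_x$ with common clocks. Let $Z$ be the discrepancy between the first two, and $Y$ the discrepancy between the last two. A killed discrepancy is placed at $0$ or $N+1$, according to where it was killed. Write $S(k):=S_{T-t}(\eta_t,k)$, with $S(0)=S(N+1)=0$, and set

$$
\mathcal M_t:=\begin{cases}S(Y),&Z<Y,\\ qS(Y)+(1-q)S(Z),&Z\ge Y.\end{cases}
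$$

We claim that $\mathcal M$ is a martingale. Unless the ringing bond joins $Y$ to $Z$, each of them moves as a second class particle of $\eta$, and they do not cross.

Suppose that $\{Y,Z\}=\{k,k+1\}\subseteq\{1,\dots,N\}$, and let $\partial S:=S(k+1)-S(k)$. This bond contributes $\partial S$ to $\mathcal KS(k)$ and $-q\,\partial S$ to $\mathcal KS(k+1)$.

* If $Z<Y$, the two swap at rate $1$, which gives the drift $-q\,\partial S$.
* If $Y<Z$, they swap at rate $q$, which gives the drift $q^2\partial S=q\,\partial S+(1-q)(-q\,\partial S)$.

In both cases the drift is obtained by replacing $S$ with $\mathcal KS$ in $\mathcal M$. It is therefore cancelled by the time derivative, which proves the claim.

Now $\mathcal M_0=S_T(\eta,x)$, while $\mathcal M_T\ge q\,\mathbf 1\{1\le Y_T\le N\}$. ∎

## 5 Analysis of the boundary layers

In this section we prove Proposition 3.2. We first use time reversal to maintain a prescribed density profile for a short macroscopic time, and then iterate.

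### 5.1 The tilted dynamics

Let $r_*:=1$ if $c=b$, and $r_*:=4/5$ if $c>b$. Set

$$
v:=(1-q)(1-\rho-\sigma),\qquad\Delta:=f(\sigma)-f(\rho)=v(\sigma-\rho).
$$

For $k\in\{2,3\}$ and $0\le t<1/100$, define a density profile on $[0,1]$ by

$$
u^k_t:=\begin{cases}\rho&\text{on }[0,\tfrac15+vt],\\ \sigma&\text{on }(\tfrac15+vt,\tfrac k5],\\ 1-\sigma&\text{on }(\tfrac k5,r_*],\\ \sigma&\text{on }(r_*,1].\end{cases}
$$

It is a weak solution of $\partial_tu+\partial_rf(u)=0$. We measure the distance from a configuration to a profile by

$$
\|\eta-u\|:=\max_{0\le x\le N}\Big|\frac1N\sum_{y\le x}\eta(y)-\int_0^{x/N}u\Big| .
$$

**Proposition 5.1.** *There are $\varepsilon\in(0,1/100)$, numbers $\kappa_N\to0$, and events $A_N$ depending only on the clocks up to time $T=\varepsilon N$, such that*

$$
\mathbb P(A_N)\ge z^{\Delta T}e^{-\lambda T-o(N)}. \tag{5.1}
$$

*On $A_N$, for every initial condition and for $k\in\{2,3\}$,*

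$$
\|\eta_T-u^k_\varepsilon\|\le2\|\eta_0-u_0^k\|+\kappa_N. \tag{5.2}
$$

*Proof.* All limits in this proof are in probability, as $N\to\infty$.

*Step 1. Two changes of measure.* Let $x_*:=\lfloor r_*N\rfloor$. We introduce two auxiliary processes with independent initial conditions. Both use the bulk clocks of $\eta$.

* $\omega^{\mathrm L}$ is an $\mathrm{ASEP}(a,z/a)$ started from its measure $\nu^0$, which is Bernoulli with density $\rho$. It uses the clocks of $\eta$ at bond $0$ and independent clocks at bond $N$.
* $\omega^{\mathrm R}$ is an $\mathrm{ASEP}(1/(zc),c)$ started from its measure $\nu^{x_*}$. It uses independent clocks at bond $0$. At bond $N$ it uses the clocks of $\eta$ if $c=b$, and independent clocks otherwise.

By Proposition 2.2, the variables

$$
D^{\mathrm L}:=z^{J_0^{\omega^{\mathrm L}}(T)}e^{-(1-q)(\rho-\rho_{\mathrm L})T},\qquad D^{\mathrm R}:=z^{-J_{x_*}^{\omega^{\mathrm R}}(T)}e^{-(1-q)(\sigma-\frac1{1+c})T}
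$$

have mean one. Let $\mathbb P^{\mathrm L}:=D^{\mathrm L}\mathbb P$ and $\mathbb P^{\mathrm R}:=D^{\mathrm R}\mathbb P$. By (1.3),

$$
D^{\mathrm L}D^{\mathrm R}=z^{J_0^{\omega^{\mathrm L}}(T)-J_{x_*}^{\omega^{\mathrm R}}(T)}e^{\lambda T}. \tag{5.3}
$$

*Step 2. Time reversal.* By Proposition 2.2, under $\mathbb P^{\mathrm L}$ the time reversal of $\omega^{\mathrm L}$ is an exclusion process with leftward drift, started from density $\rho$. Its mirror image has left reservoir density $\rho<1/2$ and right reservoir density $\rho_{\mathrm L}<\rho$. By Lemma A.1(a), under $\mathbb P^{\mathrm L}$,

$$
J^{\omega^{\mathrm L}}_{\lfloor rN\rfloor}(T)/T\to f(\rho)\qquad\text{for all }r\in[0,1]. \tag{5.4}
$$

Since $\omega_T^{\mathrm L}$ is Bernoulli, conservation of particles then gives $\|\omega_0^{\mathrm L}-\rho\|\to0$.

Under $\mathbb P^{\mathrm R}$, the holes of the time reversal of $\omega^{\mathrm R}$ form an open ASEP with reservoir densities $\sigma$ and $1/(1+c)$.

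* If $c=b$, this process starts from density $\sigma$. The inequality $zc^2\ge1$ is equivalent to $1/(1+c)\le1-\sigma$, so Lemma A.1(a) applies.
* If $c>b$, then $zc^2=1$ and $1/(1+c)=1-\sigma$. The process starts from a standing shock at $x_*$, and Lemmas 2.1 and A.1(b) apply.

In both cases, under $\mathbb P^{\mathrm R}$,

$$
J^{\omega^{\mathrm R}}_{\lfloor rN\rfloor}(T)/T\to f(\sigma)\qquad\text{for }r\in[0,1]\text{ with }|r-r_*|\le\tfrac18. \tag{5.5}
$$

By conservation, the density profile of $\omega_0^{\mathrm R}$ converges to $u_0^k$ on this window.

*Step 3. Combining the tilts.* Define $\tilde D^{\mathrm L}$ like $D^{\mathrm L}$, but with all clocks at distance more than $\ell$ from bond $0$ erased. Define $\tilde D^{\mathrm R}$ in the same way around bond $x_*$. These two variables are independent. They equal $D^{\mathrm L}$ and $D^{\mathrm R}$ on the event $\mathcal G$ of Lemma 2.1.

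A current is bounded by the number of rings at its bond. Hence these four variables, and $\tilde D^{\mathrm L}\tilde D^{\mathrm R}$, have second moments at most $e^{CT}$. Fix $\varepsilon<1/100$ so that Lemma 2.1 applies and $C\varepsilon<1/2$. By the Cauchy–Schwarz inequality,

$$
\mathbb E|\tilde D^{\mathrm L}-D^{\mathrm L}|+\mathbb E|\tilde D^{\mathrm R}-D^{\mathrm R}|\to0 .
$$

Let $\mathbb Q$ be the probability measure proportional to $\tilde D^{\mathrm L}\tilde D^{\mathrm R}\,\mathbb P$. The normalizing constant tends to one. By the same estimate, the probability of $\mathcal G$ tends to one under $\mathbb P^{\mathrm L}$, $\mathbb P^{\mathrm R}$ and $\mathbb Q$. From (5.3)–(5.5) and independence, under $\mathbb Q$,

$$
\frac1T\log\frac{d\mathbb Q}{d\mathbb P}\to\lambda-\Delta\log z. \tag{5.6}
$$

*Step 4. The original process under $\mathbb Q$.* Start $\eta$ from a deterministic configuration with $\|\eta_0-u_0^k\|\le1/N$. We claim that under $\mathbb Q$, for each $r\in[0,1]$,

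$$
\frac1NJ^\eta_{\lfloor rN\rfloor}(T)\to\int_0^\varepsilon f(u^k_t(r))\,dt. \tag{5.7}
$$

On $\mathcal G$, the left side depends only on the clocks within distance $\ell$ of $\lfloor rN\rfloor$. There are three cases.

* If $r\le1/10$, the laws of these clocks under $\mathbb Q$ and $\mathbb P^{\mathrm L}$ differ by $o(1)$ in total variation. We compare $\eta$ with $\omega^{\mathrm L}$ by Lemma 2.1 and use (5.4).
* If $|r-r_*|\le1/10$, we argue in the same way with $\mathbb P^{\mathrm R}$, $\omega^{\mathrm R}$ and (5.5).
* Otherwise these clocks have the same law under $\mathbb Q$ as under $\mathbb P$. If $r<r_*$, then within distance $1/100$ of $r$ the profile $u_0^k$ is constant or has a single upward jump, and we use Lemmas 2.1 and A.1(b). If $r>r_*$, the profile equals $\sigma$ there and $\rho_{\mathrm R}<c/(1+c)=\sigma$, so we use Lemmas 2.1 and A.1(a).

This proves (5.7). Heights are Lipschitz in space, so conservation gives $\|\eta_T-u_\varepsilon^k\|\to0$ under $\mathbb Q$.

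*Step 5. Conclusion.* Let $A_N$ be the event that $\|\eta_T-u^k_\varepsilon\|\le\kappa_N'$ for both initial conditions of Step 4. Here $\kappa'_N\to0$ slowly enough that $\mathbb Q(A_N)\to1$. Then (5.6) gives (5.1). The contraction property in (M1) gives (5.2), with $\kappa_N=\kappa_N'+2/N$. ∎

### 5.2 Proof of Proposition 3.2

Since $u_0^3\le u_0^2$, we can choose initial conditions $\eta^0_0\le\eta_0^1\le\dots\le\eta_0^M$ such that consecutive ones differ by one particle and

$$
\|\eta^0_0-u^3_0\|\to0,\qquad\|\eta_0^M-u_0^2\|\to0 . \tag{5.8}
$$

Then $M=(1-2\sigma)N/5+o(N)$. We run all these processes with common clocks for $n$ periods of length $T=\varepsilon N$.

At the end of each period we insert particles as follows. Let $p:=(\sigma-\rho)/(1-\rho)$. List from left to right the empty sites of $\eta^0$ in the interval $(N/5,\,N/5+vT]$. Select the $j$th of them if $\lfloor jp\rfloor>\lfloor(j-1)p\rfloor$, and fill the selected sites in every process. Let $K$ be the total number of selections. If $\rho=\sigma$, then $K=0$.

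Let $Y^i$ be the discrepancy between $\eta^{i-1}$ and $\eta^i$. Call $i$ *good* if, at the end of each period, $Y^i$ is alive and lies to the right of $3N/10$. All insertions then take place to its left. Applying the Markov property at the end of each period, and Lemma 4.2 to each inserted particle, we get

$$
S_{nT}(\eta_0^{i-1},Y_0^i)\ge\mathbb E\big[q^K;\ i\text{ is good}\big]. \tag{5.9}
$$

Suppose that the clocks in every period lie in the corresponding time shift of $A_N$. This has probability $\mathbb P(A_N)^n$. By (5.2), at the end of the first period $\eta^0$ and $\eta^M$ are within $o(1)$ of $u_\varepsilon^3$ and $u_\varepsilon^2$. They therefore have $o(N)$ discrepancies in $[1,3N/10]$, and $M-o(N)$ discrepancies to the right of this interval. Hence only $o(N)$ indices fail to be good at this time.

The insertion selects $p(1-\rho)vT+o(N)=\Delta T+o(N)$ sites. It raises the density of $\eta^0$ on $(\frac15,\frac15+v\varepsilon]$ from $\rho$ to $\sigma$. It does the same for $\eta^M$, which differs from $\eta^0$ at only $o(N)$ sites there. Thus (5.8) holds again at the start of the next period.

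By induction over the $n$ periods, $K=n\Delta T+o(N)$, and for large $N$ some index is good. Summing (5.9) over $i$ and using (5.1), we obtain

$$
M\max_{\eta,x}S_{nT}(\eta,x)\ge(qz)^{n\Delta T}e^{-\lambda nT-o(N)} .
$$

By (1.5), either $\Delta=0$ and $K=0$, or $qz=1$. In both cases the first factor on the right equals one. ∎

## Appendix A. Basic properties of the exclusion process

### A.1 Laws of large numbers

We use two classical results about the ASEP on $\mathbb Z$.

* Every translation invariant stationary measure is a mixture of Bernoulli measures [19, Thm. VIII.3.9].
* From product initial data, the empirical density converges in probability under Euler scaling to the entropy solution of $\partial_tu+\partial_rf(u)=0$ [22].

**Lemma A.1.** *Let $T=\varepsilon N$.*

*(a) Consider an open ASEP with left reservoir density $\varrho\in(0,1/2)$ and right reservoir density $\varrho'\le1-\varrho$, started from the Bernoulli measure of density $\varrho$. Then $J_{\lfloor rN\rfloor}(T)/T\to f(\varrho)$ in probability for every $r\in[0,1]$.*

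*(b) Consider the ASEP on $\mathbb Z$, started from the product measure with density $\varrho$ to the left of $r_0N$ and density $\varrho'\ge\varrho$ to the right. Let $u_t$ be the initial profile translated by $(1-q)(1-\varrho-\varrho')t$. Then $J_{\lfloor rN\rfloor}(T)/N\to\int_0^\varepsilon f(u_t(r))\,dt$ in probability for every $r\in\mathbb R$.*

*Proof.* We start with (a), using the monotone comparisons introduced in [18]. Suppose first that $\varrho'=\varrho$, so that the process is stationary. The average of $J_x(T)$ over the bulk bonds is a martingale of variance $O(1)$ plus the time integral of the spatial average of

$$
j_x:=\eta(x)(1-\eta(x+1))-q\,\eta(x+1)(1-\eta(x)).
$$

That spatial average has mean $f(\varrho)$ and variance $O(1/N)$. Moreover, $J_x(T)-J_y(T)$ is a difference of two binomial variables with the same law, so it is $O(\sqrt N)$ in $L^2$. This proves (a) in the stationary case.

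For general $\varrho'$, let $\omega$ be the stationary process with the same initial condition, obtained by changing $\beta$ so that the right density becomes $\varrho$. Average the law of $\eta_t$ over $t\le T$ and over spatial shifts. Every limit point is translation invariant and stationary for the ASEP on $\mathbb Z$. It is therefore a mixture of Bernoulli measures, with some mixing measure $m$. Along the corresponding subsequence, the spatial average of $\mathbb EJ^\eta_x(T)/T$ tends to $\int f\,dm$.

* If $\varrho'<\varrho$, then $\eta\le\omega$ and $J^\eta\ge J^\omega$. So $m$ is supported in $[0,\varrho]$, where $f\le f(\varrho)$.
* If $\varrho'>\varrho$, then $\eta\ge\omega$ and $J^\eta\le J^\omega$. Also, $\eta$ is dominated by a stationary process of density $\varrho'$, obtained by increasing $\alpha$. So $m$ is supported in $[\varrho,\varrho']$, where $f\ge f(\varrho)$.

In both cases the spatial average of $\mathbb E|J_x^\eta(T)-J_x^\omega(T)|$ is $o(N)$. The difference is $1$-Lipschitz in $x$, so it is $o(N)$ in probability, uniformly in $x$. This proves (a).

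In (b), $u$ is the entropy solution. Far to the left of $r_0N$, the current agrees with that of the stationary process with high probability, by the finite speed argument of Lemma 2.1. Conservation of particles and the convergence of the density then give the claim at every $r$. ∎

### A.2 Proof of Lemma 3.3

For each fixed accuracy, continuous-time biased card shuffling on $n$ sites mixes in time $O(n)$ [2, 15]. The closed ASEP, with or without a second class particle, is a projection of this chain. Its stationary weights are proportional to $q^{\text{inversions}}$. Hence the *sorted* state, with the holes on the left and the particles on the right, has stationary probability at least $(1-q)\prod_{j\ge1}(1-q^j)$.

It follows that there are $C_0,p_0>0$ with the following property. On at most $2N$ sites and from any initial state, the closed process is sorted at time $t_0:=C_0N$ with probability at least $p_0$.

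We write states of the killed chain as words, with $*$ for the second class particle. Silencing the clocks at a bounded number of bonds for time $t_0$ has probability at least $e^{-CN}$. We claim that each of the following moves can be made in time $t_0$ with probability at least $e^{-CN}$.

1. *From any state with $k$ particles to $0^{N-1-k}*1^k$.* Silence the boundary clocks.

2. *From $1^k*0^{N-1-k}$ to any given state with $k$ particles.* Silence the boundary clocks. The transposed jump rates of the closed chain are those of its mirror image. The total jump rates of the two chains differ by at most $4$, since the patterns $10$ and $01$ alternate on each side of $*$. Reversing paths, the required probability for the closed chain is at least $e^{-4t_0}p_0$.

3. *From $0^l*1^k$ to a state with any prescribed numbers of particles on the two sides of $*$, without moving $*$.* Silence the two bonds adjacent to $*$ and the backward boundary clocks. Suppose first that $\alpha=1$. Compare the heights of the left segment with those of the closed process started from $1^l0^l$. This shows that the segment is full by time $t_0$ with probability at least $p_0$. By the Cauchy–Schwarz inequality, the probability is at least $e^{-CN}$ for general $\alpha$. Silence the entry clock once the prescribed number of particles has entered. The right segment is independent and is treated symmetrically.

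Now take any initial state, and any target state with $k$ particles. We sort, use move 3 to bring the number of particles to $N-1-k$, and sort again. This leads to $0^k*1^{N-1-k}$. Move 3 then leads to $1^k*0^{N-1-k}$, and move 2 leads to the target. So every entry of $e^{5t_0\mathcal K}$ is at least $e^{-CN}$.

Applying this to the eigenfunction of Lemma 2.3 gives $\min g\ge e^{-CN}\max g$. Therefore

$$
S_t\le\frac{e^{t\mathcal K}g}{\min g}\le e^{CN-\lambda_Nt}. \qquad∎
$$
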